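\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\OO{{\mathcal O}}
\newcommand\pp{{\mathfrak p}}
\newcommand\qq{{\mathfrak q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title[Hypersurfaces with the complement of a hyperplane]{Smooth affine hypersurfaces with\\ the complement of a hyperplane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article treats Kraft's Complement Problem for the simplest hypersurface, a hyperplane of the complex affine space $\A^n$.

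For every $n\ge 5$ we construct infinitely many smooth hypersurfaces of $\A^n$ whose complements are isomorphic to that of a hyperplane, and whose fundamental groups are infinite and pairwise non-isomorphic. Each is the zero set of a polynomial without critical points, all of whose other fibres are affine spaces. The construction rests on a surgery of affine surfaces which changes their topology but not their extended Rees algebras. The same surgery shows that the fourfolds $uv=p$ over the contractible surfaces of tom Dieck and Petrie are stably isomorphic to affine space.

Finally, we show that every irreducible hypersurface has a cylinder which is not determined by its complement.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Complement Problem of Hanspeter Kraft \cite{Kra96} asks whether two irreducible hypersurfaces of $\A^n$ with isomorphic complements must be isomorphic. Poloni gave counterexamples for $n\ge 3$ \cite{Pol16}, and Blanc, Furter and Hemmig gave counterexamples for $n=2$ \cite{BFH19}. In both papers the two hypersurfaces are built for the purpose, and when both are smooth they are diffeomorphic. Neither construction reaches the most basic case:
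\begin{quote}
Let $H\subset \A^n$ be a closed hypersurface whose complement is isomorphic to the complement of a hyperplane. Is $H$ isomorphic to $\A^{n-1}$?
\end{quote}
We work over $\C$ and write $\A^1_*=\A^1\setminus\{0\}$. In algebraic terms, we are given $f\in\C[x_1,\dots,x_n]$ such that $\C[x_1,\dots,x_n,\frac1f]$ is a polynomial ring over $\C[f,\frac1f]$, and we ask whether $\C[x_1,\dots,x_n]/(f)$ is a polynomial ring.

The answer is positive for $n=2$ \cite[\S2.2]{BFH19}. It is positive for $n=3$ by Kaliman's theorem that a polynomial in three variables whose general fibres are planes is a variable \cite{Kal02}. In any dimension, if $H$ is smooth then it has the integral homology of a point (Lemma~\ref{Lem:Basic}). Our main result shows that a smooth $H$ can nevertheless be far from an affine space, even topologically. For $k\ge1$, let $S_k\subset\A^3=\Spec\C[p,q,z]$ be the smooth surface
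\[
\frac{(1+pz)^2-(1+qz)^{6k+1}}{z}=z^2 .
\]

\begin{theorem}\label{Thm:Main}
Let $n\ge5$. For each $k\ge1$ there is a smooth irreducible closed hypersurface $H_k\subset\A^n$ such that
\[
\A^n\setminus H_k\simeq \A^1_*\times\A^{n-1}\qquad\text{and}\qquad H_k\simeq S_k\times\A^{n-3}.
\]
The fundamental group of $H_k$ is that of the Brieskorn homology sphere $\Sigma(2,3,6k+1)$. These groups are infinite and pairwise non-isomorphic.
\end{theorem}

\begin{corollary}\label{Cor:Poly}
For each $n\ge5$ there is a polynomial $\A^n\to\A^1$ without critical points which is a trivial $\A^{n-1}$-bundle over $\A^1_*$ and whose zero fibre has infinite fundamental group.
\end{corollary}

Thus the complement of a hyperplane does not determine it among smooth hypersurfaces, whether up to isomorphism, biholomorphism or homotopy equivalence.

If singular hypersurfaces are allowed, an example is within easy reach of recent work. OpenAI \cite{OAI26b} disproved the Abhyankar--Sathaye conjecture with a polynomial on $\A^4$ that has one fibre isomorphic to $\A^3$ and another which is singular. We observe in \S\ref{Sub:Four} that the same computation trivialises the complement of the singular fibre. Together with the positive results above, this gives the exact range of dimensions.

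\begin{proposition}\label{Prop:Range}
The hyperplane of $\A^n$ is determined up to isomorphism by its complement if and only if $n\le3$.
\end{proposition}

That example is detected by its singularities, and Theorem~\ref{Thm:Main} needs a different mechanism. If $Z\subset\A^n$ is a closed subvariety with ideal $I$, its \emph{extended Rees algebra} is $\OO(\A^n)[h,I/h]$. The spectrum of this algebra is $\A^1_*\times\A^n$ with one divisor added, and this divisor is the normal bundle of $Z$ when $Z$ is smooth. Asanuma showed that the algebra is stably polynomial when $Z$ is an affine space \cite{Asa99}. We need it to be polynomial for a surface that is not simply connected. This comes from the following invariance property.

\begin{theorem}\label{Thm:Surgery}
Let $W$ be a smooth irreducible affine surface. Suppose that the divisor of some $t\in\OO(W)$ is $L+L'$, where $L,L'\simeq\A^1$ meet transversally in one point. Then the surfaces $W\setminus L$ and $W\setminus L'$, embedded in any way as closed subvarieties of $\A^6$, have isomorphic extended Rees algebras.
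\end{theorem}

To pass from $W\setminus L$ to $W\setminus L'$, one removes a curve isomorphic to $\A^1_*$ and glues in another. These are the curves to which the uniqueness statement of \cite[Corollary~1.1]{BFH19} does not apply. The surface $S_k$ comes from the plane by such a surgery, of order $k$, along the curve $(1+pz)^2=z^3$. This is an algebraic form of Dehn surgery on the trefoil knot.

Theorem~\ref{Thm:Surgery} is proved in Section~\ref{Sec:Surgery}, in a sharper form which keeps track of the embeddings. In the Rees variety of $W$, the fibre $t=0$ is a cylinder over the quadric cone $hs=xy$. The two Rees varieties that we compare are affine modifications along two planes of the same ruling of this cone. We move one plane onto the other by automorphisms of the ambient variety. These are the automorphisms of the hypersurfaces $uv=p$ used by Kaliman and Zaidenberg \cite{KZ99}, made available in higher codimension by a suitable projection.

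In Section~\ref{Sec:Families} we apply the surgery to the following surfaces. Let $a,b,c\ge1$ be pairwise coprime, let $r\ge1$, and let $f,g\in\C[z]$ satisfy $f(0)=g(0)=1$ and $f^a-g^b\equiv z^c \pmod{z^r}$. Put
\begin{equation}\label{Eq:Psi}
\Psi=\frac{(f+z^rp)^a-(g+z^rq)^b-z^c}{z^r}\in\C[p,q,z].
\end{equation}

\begin{theorem}\label{Thm:Families}
Let $S\subset\A^3$ be the surface $\Psi=0$. Assume that $c=1$ or that $b\equiv1\pmod{ac}$.
\begin{enumerate}[$(1)$]
\item The fourfold $X\subset\A^5$ given by $hs=\Psi(p,q,z)$ satisfies $X\times\A^3\simeq\A^7$.
\item For each $n\ge7$, the variety $S\times\A^{n-3}$ is isomorphic to a closed hypersurface of $\A^n$ with complement $\A^1_*\times\A^{n-1}$.
\end{enumerate}
\end{theorem}

For $c=r=1$ these are the contractible surfaces of tom Dieck and Petrie \cite{tDP90}. By \cite{KML96}, the case $c=1$ contains every smooth contractible surface of logarithmic Kodaira dimension one. Such surfaces have moduli \cite{FZ94} and are determined by their cylinders \cite{IF77}. So for $n\ge7$, uncountably many pairwise non-isomorphic smooth hypersurfaces have the complement of a hyperplane.

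Kaliman and Zaidenberg proposed contractible hypersurfaces $uv=p$ as candidates for exotic affine spaces \cite{KZ99}. Part (1) shows that no stable invariant distinguishes the above ones from affine space. The counterexamples to cancellation in \cite{OAI26a,ADWW26} are stably trivial because they are fibred in affine spaces. That argument is not available for $h\colon X\to\A^1$, whose zero fibre is $S\times\A^1$.

Theorem~\ref{Thm:Main} is proved in Section~\ref{Sec:Low}, where an explicit choice of generators lowers the dimension from seven to five. In Section~\ref{Sec:Related} we pass from the hyperplane to arbitrary hypersurfaces. In the plane, failures of the Complement Problem are exceptional \cite[Theorem~1]{BFH19}. After taking cylinders, they occur for every hypersurface.

\begin{theorem}\label{Thm:All}
Let $E\subset\A^n$, $n\ge2$, be an irreducible closed hypersurface. For all large $k$, there is an irreducible closed hypersurface $E'\subset\A^{n+k}$ which is not isomorphic to $E\times\A^k$ and whose complement is isomorphic to $(\A^n\setminus E)\times\A^k$. If $E$ is smooth of non-negative logarithmic Kodaira dimension, then $E'$ can be chosen smooth.
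\end{theorem}

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Basic properties}

\begin{lemma}\label{Lem:Basic}
Let $H\subset\A^n$ be a hypersurface with reduced equation $f$, such that $\A^n\setminus H\simeq\A^1_*\times\A^{n-1}$. Then $H$ is irreducible, and $f$ is a trivial $\A^{n-1}$-bundle over $\A^1_*$. If $H$ is smooth, it has the integral homology of a point.
\end{lemma}

\begin{proof}
The group $\OO(\A^n\setminus H)^*/\C^*$ is free on the irreducible factors of $f$. It is also generated by the coordinate $h$ of $\A^1_*$. So $f$ is irreducible and equals $\lambda h^{\pm1}$ with $\lambda\in\C^*$. If $H$ is smooth, the Thom isomorphism gives $H_j(H,\Z)\simeq H_{j+1}(\A^n\setminus H,\Z)$ for all $j\ge0$.
\end{proof}

\begin{lemma}\label{Lem:Algebra}
Let $B$ be a finitely generated $\C$-domain and let $t,\delta\in B$ be non-zero.
\begin{enumerate}[$(1)$]
\item\label{Patch} If $(t,\delta)=B$, then $B=B[\frac1t]\cap B[\frac1\delta]$.
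\item\label{Clear} If $D$ is a locally nilpotent derivation of $B[\frac1\delta]$ with $D\delta=0$, then $\delta^ND$ restricts to a locally nilpotent derivation of $B$ for large $N$.
\item\label{Regular} If $Q_1,\dots,Q_m\in B$ form a regular sequence in $B/tB$, then $t$ is not a zero divisor in $B/(Q_1,\dots,Q_m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is the sheaf property. For (2), choose $N$ so that $\delta^ND$ sends a finite set of generators of $B$ into $B$. For (3), suppose that $tF=\sum a_iQ_i$. The relations of a regular sequence are the Koszul relations, so $a_i=\sum_j c_{ij}Q_j+ta_i'$ with $(c_{ij})$ skew-symmetric. Hence $F=\sum a_i'Q_i$.
\end{proof}

\subsection{Extended Rees algebras}

Let $P$ be a polynomial ring in $n$ variables and let $I\subset P$ be the prime ideal of a variety $Z\subset\A^n$. We write
\[
R(I)=P[h,I/h]\subset P[h,h^{-1}].
\]
Then $R(I)[\frac1h]=P[h,h^{-1}]$ and $R(I)/(h)=\bigoplus_{j\ge0}I^j/I^{j+1}$. If $Z$ is a linear subspace in some system of coordinates, then $R(I)$ is a polynomial ring. Composing the embedding with $\A^n\subset\A^{n+1}$ adds one variable to $R(I)$.

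\begin{lemma}\label{Lem:ReesToComplement}
Let $n\ge4$ and suppose that $Z$ is isomorphic to a smooth closed surface in $\A^3$. If $R(I)$ is a polynomial ring, then for every $N\ge n+1$ there is a closed hypersurface of $\A^N$ isomorphic to $Z\times\A^{N-3}$ with complement $\A^1_*\times\A^{N-1}$.
\end{lemma}

\begin{proof}
It suffices to treat $N=n+1$. The hypersurface $h=0$ of $\Spec R(I)\simeq\A^{n+1}$ has the required complement and is the normal bundle of $Z$ in $\A^n$. The tangent bundle of $Z$ is stably trivial, hence so is this normal bundle. A stably trivial vector bundle on an affine surface over $\C$ is trivial \cite[Theorem~1]{MS76}.
\end{proof}

Any two closed embeddings of a smooth affine variety of dimension $d$ in $\A^n$, with $n\ge2d+2$, differ by an automorphism of $\A^n$ \cite{Kal91,Sri91}. For a smooth irreducible affine surface $Z$, the extended Rees algebra of a closed embedding $Z\subset\A^6$ therefore depends only on $Z$, up to isomorphism. We denote it by $R(Z)$. In particular, $R(\A^2)$ is a polynomial ring in seven variables.

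\section{Surgery of surfaces and Rees algebras}\label{Sec:Surgery}

\subsection{Rescaled embeddings}

Let $P=\C[t,x,y,w]$, where $w=(w_1,\dots,w_m)$. Let $k\ge1$ and let $I\subset P$ be a prime ideal such that
\begin{equation}\tag{$*_k$}
I+(t^k)=(t^k,xy,w_1,\dots,w_m).
\end{equation}
Then $t\notin I$ and $\dim P/I=2$. For integers $\alpha,\beta\ge0$ with $\alpha+\beta\le k$, we define a polynomial ring and a prime ideal by
\[
P_{\alpha,\beta}=\C\Big[t,\frac{x}{t^\alpha},\frac{y}{t^\beta},\frac{w_1}{t^\alpha},\dots,\frac{w_m}{t^\alpha}\Big],\qquad I_{\alpha,\beta}=P_{\alpha,\beta}\cap I[\tfrac1t].
\]
The aim of this section is the following statement.

\begin{proposition}\label{Prop:Key}
The algebras $R(I_{0,k})$ and $R(I_{k,0})$ are isomorphic.
\end{proposition}

We fix $Q_0,\dots,Q_m\in I$ with $Q_0\equiv xy$ and $Q_i\equiv w_i \pmod{t^k}$ for $i\ge1$. Since $I\cap t^kP=t^kI$, we have
\begin{equation}\label{Eq:Nak}
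I=(Q_0,\dots,Q_m)+t^kI.
\end{equation}
By Nakayama's lemma there is $\delta\in1+tP$ with $\delta I\subset(Q_0,\dots,Q_m)$.

\begin{lemma}\label{Lem:Models}
The ideal $I_{\alpha,\beta}[\frac1\delta]$ is generated by $Q_0/t^{\alpha+\beta}$ and the $Q_i/t^\alpha$, $i\ge1$. If $\alpha+\beta<k$, then $I_{\alpha,\beta}$ satisfies $(*_1)$ in the given coordinates of $P_{\alpha,\beta}$.
\end{lemma}

\begin{proof}
Call these elements $Q_0',\dots,Q_m'$, let $J\subset P_{\alpha,\beta}$ be the ideal they generate, and write $t,x',y',w'$ for the coordinates of $P_{\alpha,\beta}$. Modulo $t$ we have $Q_0'\equiv x'y'+r_0$ and $Q_i'\equiv w_i'+r_i$, where:
\begin{itemize}
\item all $r_j$ vanish if $\alpha+\beta<k$;
\item all $r_j$ lie in $\C[y']$ if $\alpha>0$;
\item $r_0\in\C[x',w']$ and $r_1=\dots=r_m=0$ if $(\alpha,\beta)=(0,k)$.
\end{itemize}
In each case $Q_1',\dots,Q_m',Q_0'$ is a regular sequence modulo $t$. So $t$ is not a zero divisor modulo $J$, by Lemma~\ref{Lem:Algebra}\eqref{Regular}. If $F\in I_{\alpha,\beta}$, then $t^N\delta F\in J$ for some $N$, and hence $\delta F\in J$. This proves the first assertion. Since $\delta\equiv1\pmod t$, it also gives $I_{\alpha,\beta}+(t)=J+(t)$, and the second assertion follows.
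\end{proof}

If Proposition~\ref{Prop:Key} holds for $k=1$, we can apply it to each $I_{\alpha,\beta}$ with $\alpha+\beta=k-1$. This gives $R(I_{\alpha,\beta+1})\simeq R(I_{\alpha+1,\beta})$, and hence the general case. \emph{In the next two subsections we assume that $k=1$.}

\subsection{Two modifications of one variety}

Write $R=R(I)$, $s=Q_0/h$ and $v_i=Q_i/h$ for $i\ge1$. Consider the ideals
\[
\pp=(t,y,s)\subset R,\qquad \qq=(t,x,h)\subset R.
\]

\begin{lemma}\label{Lem:Modifications}\leavevmode
\begin{enumerate}[$(1)$]
\item Setting $t=0$ in $P[h,h^{-1}]$ identifies $R/tR$ with
\[
\overline R=\C\Big[h,x,y,\frac{xy}h,\frac{w_1}h,\dots,\frac{w_m}h\Big].
\]
\item We have $R[\pp/t]=R(I_{0,1})$ and $R[\qq/t]\simeq R(I_{1,0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Modulo $tR$ we have $w_i\equiv hv_i$ and $xy\equiv hs$. By \eqref{Eq:Nak} we thus get surjections
\[
\C[h,x,y,s,v_1,\dots,v_m]/(hs-xy)\longrightarrow R/tR\longrightarrow\overline R.
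\]
The two outer rings are domains of the same dimension, so both maps are isomorphisms.

(2) Put $h'=h/t$ and realise $R(I_{1,0})$ as $P_{1,0}[h',I_{1,0}/h']$. All four rings then contain $P$, and all become $R[\frac1t]$ when $t$ is inverted. By Lemma~\ref{Lem:Algebra}\eqref{Patch}, it suffices to compare them after inverting $\delta$. We use Lemma~\ref{Lem:Models}. Over $P[\frac1\delta]$, both $R[\pp/t][\frac1\delta]$ and $R(I_{0,1})[\frac1\delta]$ are generated by $h,y/t,s/t$ and the $v_i$. The ring $R[\qq/t][\frac1\delta]$ is generated by $h',x/t,s$ and the $v_i$. The ring $R(I_{1,0})[\frac1\delta]$ is generated by the same elements together with the $w_i/t$. These last generators are redundant, since $w_i/t\in h'v_i+P$.
\end{proof}

It remains to find a $\C[t]$-automorphism of $R$ that sends $\pp$ onto $\qq$.

\subsection{Moving one centre onto the other}

We first project the surface to $\A^3$. We arrange that the locus where the projection is not an embedding can be removed by a polynomial in $t$ and either one of the two other coordinates, without removing any point of the fibre $t=0$.

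\begin{lemma}\label{Lem:Projection}
There are $X,Y\in P$ with $P=\C[t,X,Y,w]$, and linear forms $\ell_1,\ell_2$, such that the following hold.
\begin{enumerate}[$(1)$]
\item $X\equiv x+\ell_1(w)$ and $Y\equiv y+\ell_2(w)\pmod t$.
\item The ideal $I\cap\C[t,X,Y]$ has a generator $F$ with $F\equiv XY\pmod t$.
\item There are $\delta_1\in1+t\,\C[t,X]$ and $\delta_2\in1+t\,\C[t,Y]$ such that, for $j=1,2$, the ideal $I[\frac1{\delta_j}]$ is generated by $F$ and elements $W_{j1},\dots,W_{jm}\in I$ with
\[
W_{ji}\in\delta_jw_i+t\,\C[t,X,Y].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=P/I$. The points at infinity of the surface $\Spec A$ at which $t=0$ form a set of dimension at most one in the projective space with coordinates $x,y,w$. A general linear subspace of codimension two misses this set. So for general $\ell_1,\ell_2$, and for $X=x+\ell_1(w)$ and $Y=y+\ell_2(w)$, the ring $A$ is finite over the image $A_0$ of $\C[t,X,Y]$. Thus $A_0=\C[t,X,Y]/(F)$ for an irreducible polynomial $F$.

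We have $w_i\in tA$, so the finite $A_0$-module $M=A/A_0$ satisfies $M=tM$. Its support $\Delta\subset\A^3$ is therefore disjoint from the plane $t=0$. The irreducible surface $F=0$ contains $\Delta$ and meets this plane, so $\dim\Delta\le1$.

Consider the components of $\Delta$ on which $t$ is not constant, and the finitely many zeros of $t$ on their smooth projective models. None of these zeros lies over a point of $\Delta$, so $X$ or $Y$ has a pole at each of them. Replace $Y$ by $Y+tX^N$ with $N$ large. Then $Y$ has a pole at each of them. Next replace $X$ by $X+tY^{N'}$ with $N'$ large. Then the same holds for $X$. These changes preserve (1) and the ring $\C[t,X,Y]$.

Now the closure of the image of $\Delta$ under $(t,X)$ does not meet the line $t=0$. By the Nullstellensatz, some element of $1+t\,\C[t,X]$ vanishes on $\Delta$, and a power $\delta_1$ of it annihilates $M$. We obtain $\delta_2$ in the same way from $(t,Y)$.

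In $A$ we have $\delta_jw_i\in t\delta_jA\subset tA_0$, which gives the elements $W_{ji}$. The quotient of $P[\frac1{\delta_j}]$ by $F$ and the $W_{ji}$ is $A_0[\frac1{\delta_j}]=A[\frac1{\delta_j}]$. This proves (3). Reducing (3) modulo $t$ gives $(t,F,w)=(t,xy,w)=(t,XY,w)$. So (2) holds after multiplying $F$ by a constant.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{Prop:Key}$]
Put $U=F/h\in R$ and $V_{ji}=W_{ji}/h\in R$. By Lemma~\ref{Lem:Projection}(3), for $j=1,2$ we have the presentation
\[
R[\tfrac1{\delta_j}]=\C[t,X,Y,h,U,V_{j1},\dots,V_{jm}][\tfrac1{\delta_j}]\big/(hU-F).
\]
Indeed, the right-hand side is a domain which maps onto the left-hand side and has the same dimension. Using the first presentation for $D_1$ and the second for $D_2$, define
\[
D_1=\delta_1^N\Big(h\frac{\partial}{\partial Y}+\frac{\partial F}{\partial Y}\frac{\partial}{\partial U}\Big),\qquad
D_2=\delta_2^N\Big(U\frac{\partial}{\partial X}+\frac{\partial F}{\partial X}\frac{\partial}{\partial h}\Big).
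\]
Both derivations annihilate $hU-F$. We have $D_j\delta_j=0$, since $\delta_1$ does not involve $Y$ and $\delta_2$ does not involve $X$. They are triangular, hence locally nilpotent. For large $N$ they restrict to $R$, by Lemma~\ref{Lem:Algebra}\eqref{Clear}. As $D_j$ annihilates $t$ and the $V_{ji}$, we get two $\C[t]$-automorphisms of $R$:
\[
\sigma_1=\exp\big((1+\ell_2(V_{11},\dots,V_{1m}))D_1\big),\qquad \sigma_2=\exp(D_2).
\]

We now compute in $\overline R=R/tR$, using Lemma~\ref{Lem:Modifications}(1). There we have $\delta_j=1$, $U=XY/h$ and $V_{1i}=V_{2i}=v_i=w_i/h$. Put $\lambda_j=\ell_j(v_1,\dots,v_m)$. Then
\[
x=X-\lambda_1h,\qquad y=Y-\lambda_2h,\qquad s=\frac{xy}h=(U-\lambda_2X)-\lambda_1y.
\]
The images of $\pp$ and $\qq$ are therefore
\[
\overline\pp=(Y-\lambda_2h,\ U-\lambda_2X),\qquad \overline\qq=(X,h).
\]
On $\overline R$, the automorphism $\sigma_1$ fixes $h,X,\lambda_2$ and sends $Y$ to $Y+(1+\lambda_2)h$ and $U$ to $U+(1+\lambda_2)X$. The automorphism $\sigma_2$ sends $X$ to $X+U$ and $h$ to $h+Y$. Hence
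\[
\sigma_1(\overline\pp)=(Y+h,\ U+X)=\sigma_2(\overline\qq).
\]
Both $\pp$ and $\qq$ contain $t$, so $\sigma_2^{-1}\sigma_1(\pp)=\qq$. The extension of $\sigma_2^{-1}\sigma_1$ to $R[\frac1t]$ thus sends $R[\pp/t]$ onto $R[\qq/t]$. We conclude by Lemma~\ref{Lem:Modifications}(2).
\end{proof}

\subsection{The proof of Theorem~\ref{Thm:Surgery}}

\begin{definition}\label{Def:Surgery}
Let $A$ be a finitely generated $\C$-domain, let $k\ge1$, and let $t,x,y\in A$ induce an isomorphism
\[
\C[t,x,y]/(t^k,xy)\simeq A/t^kA,
\]
where on the left $t,x,y$ are indeterminates. We then say that the surfaces $Z=\Spec A[y/t^k]$ and $Z'=\Spec A[x/t^k]$ are \emph{related by a surgery of order $k$}.
\end{definition}

The two surfaces depend only on the classes of $x,y$ modulo $t^k$. As $A=\C[t,x,y]+t^kA$, we can generate $A$ by $t,x,y$ and finitely many elements $w_1,\dots,w_m\in t^kA$. The kernel $I$ of the corresponding map $P\to A$ satisfies $(*_k)$. Since $w_i/t^k\in A$, we have
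\begin{equation}\label{Eq:Quotients}
P_{0,k}/I_{0,k}=\OO(Z),\qquad P_{k,0}/I_{k,0}=\OO(Z').
\end{equation}

\begin{corollary}\label{Cor:Surgery}
If two smooth surfaces $Z,Z'$ are related by a surgery, then $R(Z)\simeq R(Z')$.
\end{corollary}

\begin{proof}
By \eqref{Eq:Quotients} and Proposition~\ref{Prop:Key}, it suffices to show that we can take $m=3$. Start with any $m\ge3$. The surface $\Spec A\subset\A^{m+3}$ is smooth where $t\neq0$. Its secant and tangent lines that lie in a hyperplane $t=\tau$, with $\tau\ne0$ varying, form a family of dimension at most three. Its points at infinity form a curve. So for general linear forms $\ell_1,\dots,\ell_5$, the projection
\[
\big(t,\ x+\ell_1(w),\ y+\ell_2(w),\ \ell_3(w),\ \ell_4(w),\ \ell_5(w)\big)
\]
is finite on $\Spec A$, and is injective and unramified where $t\ne0$. It is also injective and unramified along $t=0$, because its first three components generate $A/tA$. Hence it is a closed embedding.
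\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Surgery}$]
Let $A=\OO(W)$. We can choose $x,y\in A$ with $A/tA\simeq\C[x,y]/(xy)$, such that $L$ and $L'$ have ideals $(t,x)$ and $(t,y)$. The fractional ideal $t^{-1}(t,y)$ is the module of sections of $\OO_W(L)$, so $A[y/t]=\OO(W\setminus L)$. Likewise $A[x/t]=\OO(W\setminus L')$. Corollary~\ref{Cor:Surgery} applies.
\end{proof}

\section{Families of homology planes}\label{Sec:Families}

\subsection{The surfaces}

Let $a,b,c\ge1$ be pairwise coprime and let $B\subset\A^3$ be the surface
\[
u^a-t^b=z^c.
\]
By a \emph{jet of length $r$} we mean a closed subscheme $\xi\subset B$, supported at $(u,t,z)=(1,1,0)$, which $z$ maps isomorphically onto $\Spec\C[z]/(z^r)$. Its ideal is $J=(z^r,u-f,t-g)$, with $f,g\in\C[z]$ as in \eqref{Eq:Psi}, and every such pair $f,g$ defines a jet. We set
\[
S_{a,b,c}(\xi)=\Spec\OO(B)[J/z^r].
\]
Write $u=f+z^rp$ and $t=g+z^rq$. Modulo $z$, the polynomial $\Psi$ equals $ap-bq$ plus a constant. So $\Psi$ is not divisible by $z$, and $S_{a,b,c}(\xi)$ is the surface $\Psi=0$. This surface is smooth, and is the union of $B\setminus\{z=0\}$ and the line $z=0$. If $b=1$, the equation $\Psi=0$ expresses $q$ in terms of $p,z$, so
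\begin{equation}\label{Eq:Plane}
S_{a,1,c}(\xi)=\Spec\C[p,z]=\A^2.
\end{equation}

\begin{lemma}\label{Lem:Pi1}
The fundamental group of $S=S_{a,b,c}(\xi)$ is that of the Brieskorn sphere $\Sigma(a,b,c)$.
\end{lemma}

\begin{proof}
Both $S$ and $B\setminus\{0\}$ are smooth, and each is obtained from $B\setminus\{z=0\}$ by adding one smooth irreducible curve with reduced equation $z$. For $B\setminus\{0\}$, irreducibility follows from $\gcd(a,b)=1$. The morphism $S\to B\setminus\{0\}$ preserves $z$, so it sends a small disc transversal to the first curve onto a small disc transversal to the second. The two fundamental groups are thus quotients of $\pi_1(B\setminus\{z=0\})$ by the normal closure of the same loop. Finally, $B\setminus\{0\}$ retracts by deformation onto its link $\Sigma(a,b,c)$.
\end{proof}

\subsection{Changing one exponent}\label{Sub:Exponent}

Let $k\ge1$ and $b'=b+kac$, and let $B'$ be the surface $u'^a-t^{b'}=z'^c$. The substitution
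\[
u'=t^{kc}u,\qquad z'=t^{ka}z
\]
identifies the open subsets $t\ne0$ of $B$ and $B'$. It gives a bijection $\xi\mapsto\xi'$ between their jets of length $r$.

\begin{proposition}\label{Prop:Exponent}
The surfaces $S=S_{a,b,c}(\xi)$ and $S'=S_{a,b',c}(\xi')$ are related by a surgery of order $k$.
\end{proposition}

\begin{proof}
We work in the common function field of $B$ and $B'$. By construction, $\OO(S)[\frac1t]=\OO(S')[\frac1t]$. Choose integers $i\ge1$ and $j\ge0$ with $ic-ja=1$, and put
\[
x=\frac{z^j}{u^i},\qquad y=\frac{t^k}x,\qquad \theta=\frac{u^a}{z^c},\qquad C=\C[t,x,y,\theta].
\]
Then $1/z=x^a\theta^i$ and $1/u=x^c\theta^j$, and we have the relations
\begin{equation}\label{Eq:C}
xy=t^k,\qquad \theta=1+t^bx^{ac}\theta^{ic}.
\end{equation}

These relations present $C$. Indeed, in the ring that they define, $\theta$ is invertible. The element $t$ is not a zero divisor there, by Lemma~\ref{Lem:Algebra}\eqref{Regular}, so neither is $x$. After inverting $x$ we get $\OO(B)[\frac1{uz}]$, because $x,\theta$ are coordinates on the torus $uz\neq0$ and the second relation is the equation of $B$.

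For $B'$, the functions that correspond to $x$ and $\theta$ are $x/t^k=1/y$ and $\theta$. Hence
\begin{equation}\label{Eq:Charts}
C[y/t^k]=\OO(B)[\tfrac1{uz}],\qquad C[x/t^k]=\OO(B')[\tfrac1{u'z'}].
\end{equation}
Over a ring in which $t$ is nilpotent, the substitution $\theta\mapsto\theta-1-t^bx^{ac}\theta^{ic}$ is an automorphism of the polynomial ring in $\theta$. So \eqref{Eq:C} gives
\[
C/t^kC\simeq\C[t,x,y]/(t^k,xy).
\]

We now glue a neighbourhood of the fibre $t=0$ of $\Spec C$ to $S\setminus\{t=0\}$. The function $(1-t)/z$ is regular on $S$. Put
\[
\gamma=(1-t)^{c+1}\theta=u^a(1-t)\Big(\frac{1-t}z\Big)^c=(1-t)^{c+1}+t^b(1-t)\Big(\frac{1-t}z\Big)^c.
\]
Then $\gamma\in1+t\,\OO(S)$, and inverting $\gamma$ on $S$ amounts to inverting $uz(1-t)$. The analogous statements hold on $S'$, and $\gamma\in1+tC$. So \eqref{Eq:Charts} yields
\begin{equation}\label{Eq:Gamma}
\OO(S)[\tfrac1\gamma]=C[\tfrac1\gamma][y/t^k],\qquad \OO(S')[\tfrac1\gamma]=C[\tfrac1\gamma][x/t^k].
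\end{equation}
In particular $\OO(S)[\frac1{t\gamma}]=C[\frac1{t\gamma}]$. Glue $\Spec\OO(S)[\frac1t]$ and $\Spec C[\frac1\gamma]$ along the spectrum of this ring. On the resulting scheme, $t$, $\gamma$ and $(\gamma-1)/t$ are regular functions. So $t$ and $\gamma$ generate the unit ideal, and the two affine pieces are the sets $t\ne0$ and $\gamma\ne0$. The scheme is therefore affine, integral and of finite type. Its ring
\begin{equation}\label{Eq:A}
A=\OO(S)[\tfrac1t]\cap C[\tfrac1\gamma]
\end{equation}
satisfies $A[\frac1t]=\OO(S)[\frac1t]$, $A[\frac1\gamma]=C[\frac1\gamma]$ and $A/t^kA=C/t^kC$.

Choose $\tilde x,\tilde y\in A$ congruent to $x,y$ modulo $t^kC[\frac1\gamma]$. The rings $A[\tilde y/t^k]$ and $\OO(S)$ agree after inverting $t$, and by \eqref{Eq:Gamma} they agree after inverting $\gamma$. So they are equal, by Lemma~\ref{Lem:Algebra}\eqref{Patch}. In the same way $A[\tilde x/t^k]=\OO(S')$.
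\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Families}$]
By Proposition~\ref{Prop:Exponent} and Corollary~\ref{Cor:Surgery}, if $b>ac$ we may replace $b$ by $b-ac$, with a suitable jet, without changing $R(S)$. If $b\equiv1\pmod{ac}$, we reach $b=1$. If $c=1$, we may also exchange $a$ and $b$, by means of $(u,t,z)\mapsto(t,u,-z)$. The Euclidean algorithm then leads again to $b=1$. In both cases \eqref{Eq:Plane} shows that $R(S)\simeq R(\A^2)$ is a polynomial ring in seven variables.

For the embedding $S\subset\A^3\subset\A^6$ we have $\Spec R(S)=X\times\A^3$, which gives (1). Assertion (2) follows from Lemma~\ref{Lem:ReesToComplement}.
\end{proof}

\section{Examples in low dimension}\label{Sec:Low}

\subsection{Smooth hypersurfaces in dimension five}

We take $(a,b,c)=(2,1,3)$, $r=1$ and $i=j=1$ in \S\ref{Sub:Exponent}, with $f=g=1$. Then $S'=S_k$ and
\[
\OO(S)=\C[p,z],\qquad u=1+pz,\qquad t=u^2-z^3,\qquad x=\frac zu,\qquad \frac1z=x^2\theta.
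\]
Put $e=p^2-z$. From $p=\frac1x-\frac1z$ and $\frac1{x^2}=z+\frac t{z^2}$ we obtain
\begin{equation}\label{Eq:Five}
t^kp=y-t^kx^2\theta,\qquad e=(1+t)x^4\theta^2-2x\theta,\qquad t=1+2pz+z^2e.
\end{equation}
So $t^kp$ and $e$ belong to the ring $A$ of \eqref{Eq:A}, and we may choose $\tilde y=t^kp$. We fix any choice of $\tilde x$.

\begin{lemma}\label{Lem:Generators}
The ring $A$ is generated by $t,\tilde x,\tilde y,e$.
\end{lemma}

\begin{proof}
Let $A'$ be the subring that these elements generate. The ring $A'[\frac1t]$ contains $p$ and $z=p^2-e$, so $A'[\frac1t]=A[\frac1t]$.

We claim that every valuation ring $(V,\mathfrak m)$ of the function field which contains $A'$ also contains $A$. This is clear if $t\notin\mathfrak m$, so let $t\in\mathfrak m$. If we had $z\in\mathfrak m$, then $p^2=e+z$ would give $p\in V$, and the last equality of \eqref{Eq:Five} would make $t$ a unit. Hence $1/z\in V$. It follows that $\theta=1+t/z^3$ and $\gamma$ are units of $V$. Moreover $x^2=1/(z\theta)$ and $y=\tilde y+t^k/z$ lie in $V$. Thus $V\supset C[\frac1\gamma]\supset A$, as claimed.

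So $A$ is integral, and therefore finite, over $A'$. Since $A'[\frac1t]=A[\frac1t]$, we get $t^NA\subset A'$ for some $N$. On the other hand $A=A'+tA$, and hence $A=A'+t^NA=A'$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Main}$]
Choose a polynomial $\psi$ such that $w=e-\psi(t,\tilde x,\tilde y)$ lies in $t^kA$. By Lemma~\ref{Lem:Generators}, the elements $t,\tilde x,\tilde y,w$ give a presentation $A=P/I$ with $m=1$, and $I$ satisfies $(*_k)$. By \eqref{Eq:Quotients}, $I_{k,0}$ is the ideal of a closed embedding $S_k\subset\A^4$, and $I_{0,k}$ is the ideal of the embedding
\[
(t,\tilde x,p,w)\colon\Spec\C[p,z]\hookrightarrow\A^4.
\]
We have $z=p^2-w-\psi(t,\tilde x,t^kp)$. So a triangular automorphism of $\A^4$ turns this embedding into $(t,\tilde x,p,z)$, which is a graph over the $(p,z)$-plane. A second triangular automorphism makes it linear. Hence $R(I_{0,k})$ is a polynomial ring in five variables. By Proposition~\ref{Prop:Key}, so is $R(I_{k,0})$. Lemma~\ref{Lem:ReesToComplement} now gives $H_k\subset\A^n$ for every $n\ge5$.

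By Lemma~\ref{Lem:Pi1}, $\pi_1(H_k)=\pi_1(\Sigma(2,3,6k+1))$. The quotient of this group by its centre is the Fuchsian triangle group of type $(2,3,6k+1)$ \cite{Mil75}. This quotient is infinite, and the largest finite order of its elements is $6k+1$. So $\pi_1(H_k)$ is infinite and determines $k$.
\end{proof}

Corollary~\ref{Cor:Poly} follows by applying Lemma~\ref{Lem:Basic} to $H_k$.

\subsection{A singular hypersurface in dimension four}\label{Sub:Four}

The polynomial below and the computations are those of \cite{OAI26b}, up to a change of coordinates. We only carry them out over $\C[G,\frac1G]$ rather than on the single fibre $G=1$.

\begin{proof}[Proof of Proposition~$\ref{Prop:Range}$]
The case $n=1$ is clear. The cases $n=2,3$ follow from \cite[\S2.2]{BFH19}, and from Lemma~\ref{Lem:Basic} together with \cite{Kal02}. For $n\ge4$ it suffices to find a singular example in $\A^4$ and to take cylinders. In $\C[h,u,v,w]$, put
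\begin{gather*}
y=hw-u^2,\qquad x=hv-uy,\qquad s=hv^2-2uvy+wy^2,\\
X=x+s^3,\qquad Y=y-s^2,\qquad G=h+2s^2x-3sy^2+3s^3y.
\end{gather*}
Then $hs=x^2+y^3$ and $Gs=X^2+Y^3$. So the ring $\Lambda=\C[G^{\pm1},X,Y]$ contains $s,x,y,h$. Modulo $(h,y)\Lambda$ we have $x^2=0$ and $G=2s^2x$, so the unit $G$ is nilpotent. Hence $\alpha h+\beta y=1$ for some $\alpha,\beta\in\Lambda$. With $T=\alpha u+\beta v$ we get
\[
u=hT-\beta x,\qquad v=yT+\alpha x,\qquad hw=y+u^2,\qquad y^2w=s-hv^2+2uvy.
\]
As $(h,y^2)\Lambda=\Lambda$, the ring $\Lambda[T]$ contains $u,v,w$. Therefore
\[
\C[h,u,v,w][\tfrac1G]=\C[G^{\pm1},X,Y,T],
\]
and the complement of $G=0$ is $\A^1_*\times\A^3$. The units of this ring are the $\lambda G^N$ with $\lambda\in\C^*$ and $N\in\Z$, so $G$ is irreducible. At the point $(2,0,-\frac12,\frac12)$ we have $s=1$ and $X=Y=0$. So $G=(X^2+Y^3)/s$ vanishes to order at least two there, and the hypersurface is singular.
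\end{proof}

\section{Related questions}\label{Sec:Related}

\subsection{Cylinders over arbitrary hypersurfaces}

We use the following theorem of Asanuma \cite[Corollary~3.5]{Asa87}. Let $Y\to U$ be a flat morphism of affine varieties, with $U$ smooth, all of whose scheme-theoretic fibres are affine spaces of the same dimension over their residue fields. Then $Y\times\A^l$ is isomorphic over $U$ to a vector bundle, for some $l$.

\begin{proof}[Proof of Theorem~$\ref{Thm:All}$]
Choose coordinates so that $E$ is smooth at the origin, with tangent hyperplane $x_1=0$. Let $f\colon\A^d\to\A^1$ be either the polynomial $G$ of \S\ref{Sub:Four}, with $d=4$, or the equation of $H_1\subset\A^5$, with $d=5$. Define
\begin{gather*}
\Phi\colon\A^d\times\A^{2n-2}\times\A^l\to\A^n,\\
(\zeta,x_2,\dots,x_n,y_2,\dots,y_n,\eta)\mapsto\Big(f(\zeta)+\sum_{i=2}^nx_iy_i,\ x_2,\dots,x_n\Big).
\end{gather*}
Over $\A^n\setminus\{0\}$, this morphism is smooth and all its fibres are affine spaces of dimension $k=d+n-2+l$. Indeed, where $x_i\ne0$ for some $i\ge2$ we solve for $y_i$. On the remaining locus we use that $f$ is a trivial bundle over $\A^1_*$.

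Let $U=\A^n\setminus E$ and $E'=\Phi^{-1}(E)$. By Asanuma's theorem, $\Phi^{-1}(U)$ is a vector bundle over $U$ for large $l$. Both $\Phi^{-1}(U)$ and $U$ have trivial tangent bundles, so restriction to the zero section shows that this vector bundle is stably trivial. Hence, for all large $l$,
\[
\A^{n+k}\setminus E'\simeq U\times\A^k.
\]
Comparing units shows that $E'$ is irreducible. The pull-back of the equation of $E$ is a reduced equation of $E'$, because $\Phi$ is smooth over $E\setminus\{0\}$. Along $\Phi^{-1}(0)$, its differential is a non-zero multiple of $df+\sum y_i\,dx_i$.

If $f=G$, this differential vanishes at some point of $\Phi^{-1}(0)$. Then $\Phi$ maps $\Sing E'$ onto the disjoint union of $\Sing E$ and the origin. So $\Sing E'$ has more connected components than $\Sing(E\times\A^k)$, and $E'\not\simeq E\times\A^k$.

Now let $E$ be smooth of non-negative logarithmic Kodaira dimension, and let $f$ be the equation of $H_1$. Then $E'$ is smooth. Suppose that $E'\simeq E\times\A^k$. The surjection $E\times\A^k\to E$ induced by $\Phi$ is constant on each $\{x\}\times\A^k$. Otherwise a family of non-constant images of $\A^1$ would cover a dense subset of $E$, and the logarithmic Kodaira dimension would be $-\infty$. The fibre $\Phi^{-1}(0)=H_1\times\A^{n-1+l}$ is irreducible of dimension $k$, so it is isomorphic to $\A^k$. This is impossible, since $H_1$ is not simply connected.
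\end{proof}

\subsection{Two open cases}

We do not know whether a \emph{smooth} hypersurface of $\A^4$ with complement $\A^1_*\times\A^3$ must be isomorphic to $\A^3$. By Theorem~\ref{Thm:Main} and Proposition~\ref{Prop:Range}, this is the only dimension that remains for smooth hypersurfaces.

By Lemma~\ref{Lem:Basic}, if a cylinder over a smooth surface $S$ is a hypersurface with the complement of a hyperplane, then $S$ is acyclic. Theorem~\ref{Thm:Families} proves the converse for the surfaces listed there. We do not know whether it holds for every smooth acyclic surface.

\begin{thebibliography}{ADWW26}

\bibitem[Asa87]{Asa87} T.~Asanuma, \emph{Polynomial fibre rings of algebras over Noetherian rings}, Invent. Math. \textbf{87} (1987), 101--127.

\bibitem[Asa99]{Asa99} T.~Asanuma, \emph{Non-linearizable algebraic $k^*$-actions on affine spaces}, Invent. Math. \textbf{138} (1999), 281--306.

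\bibitem[ADWW26]{ADWW26} A.~Asok, A.~Dubouloz, M.~Wendt and T.~Wittich, \emph{On biregular cancellation: reconsidering the theorem economy}, arXiv:2612.13509.

\bibitem[BFH19]{BFH19} J.~Blanc, J.-P.~Furter and M.~Hemmig, \emph{Exceptional isomorphisms between complements of affine plane curves}, Duke Math. J. \textbf{168} (2019); arXiv:1609.06682.

\bibitem[tDP90]{tDP90} T.~tom Dieck and T.~Petrie, \emph{Contractible affine surfaces of Kodaira dimension one}, Japan. J. Math. \textbf{16} (1990), 147--169.

\bibitem[FZ94]{FZ94} H.~Flenner and M.~Zaidenberg, \emph{$\mathbb Q$-acyclic surfaces and their deformations}, Contemp. Math. \textbf{162} (1994), 143--208.

\bibitem[IF77]{IF77} S.~Iitaka and T.~Fujita, \emph{Cancellation theorem for algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{24} (1977), 123--127.

\bibitem[Kal91]{Kal91} S.~Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$}, Proc. Amer. Math. Soc. \textbf{113} (1991), 325--334.

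\bibitem[Kal02]{Kal02} S.~Kaliman, \emph{Polynomials with general $\C^2$-fibers are variables}, Pacific J. Math. \textbf{203} (2002), 161--190.

\bibitem[KML96]{KML96} S.~Kaliman and L.~Makar-Limanov, \emph{On morphisms into contractible surfaces of Kodaira logarithmic dimension $1$}, J. Math. Soc. Japan \textbf{48} (1996).

\bibitem[KZ99]{KZ99} S.~Kaliman and M.~Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem[Kra96]{Kra96} H.~Kraft, \emph{Challenging problems on affine $n$-space}, S\'eminaire Bourbaki, Exp. 802, Ast\'erisque \textbf{237} (1996), 295--317.

\bibitem[Mil75]{Mil75} J.~Milnor, \emph{On the $3$-dimensional Brieskorn manifolds $M(p,q,r)$}, in: Knots, groups, and $3$-manifolds, Ann. of Math. Studies \textbf{84} (1975), 175--225.

\bibitem[MS76]{MS76} M.~P.~Murthy and R.~G.~Swan, \emph{Vector bundles over affine surfaces}, Invent. Math. \textbf{36} (1976), 125--165.

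\bibitem[OAI26a]{OAI26a} OpenAI, \emph{An explicit failure of complex affine-space cancellation}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{An explicit noncoordinate polynomial with affine three-space zero fibre}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Pol16]{Pol16} P.-M.~Poloni, \emph{Counterexamples to the Complement Problem}, arXiv:1605.05169.

\bibitem[Sri91]{Sri91} V.~Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. \textbf{289} (1991), 125--132.

\end{thebibliography}

\end{document}
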